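\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\overline{\mathbb{C}}}

\title[Divergence of diagonal Pad\'e approximants]{Divergence in measure of all subsequences of diagonal Pad\'e approximants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Baker--Gammel--Wills conjecture predicted that for a function meromorphic in a disk some subsequence of its diagonal Pad\'e approximants converges locally uniformly. It was disproved by Lubinsky and by Buslaev, but their examples leave untouched the weaker conjecture of Stahl, in which only convergence in capacity is required. We show that Stahl's conjecture is false. More generally, every domain whose complement has positive capacity carries a holomorphic function for which no subsequence of the diagonal approximants converges in capacity, or even in measure. Thus, the hypothesis of the Nuttall--Pommerenke theorem cannot be relaxed by passing to subsequences.

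For the disk, the function is an explicit series of high-order derivatives of the polynomials $(1-u^k)/(1-u)$. It is holomorphic in the closed disk, and for all large $n$ its $n$-th approximant has at least $cn$ spurious poles in a fixed compact subset of the open disk.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The conjectures on the convergence of diagonal Pad\'e approximants have been weakened several times over the last sixty years. We first state our main result, which rules out one of the weakest of them. Then we recall the history of the problem and explain where the method comes from.

Let $f$ be holomorphic at infinity. For each $n$ there are polynomials $P_n$ and $Q_n\not\equiv0$, of degree at most $n$, such that
\begin{equation}\label{pade}
Q_n(z)f(z)-P_n(z)=\mathcal O\left(z^{-n-1}\right),\qquad z\to\infty .
\end{equation}
The quotient $\pi_n=P_n/Q_n$ does not depend on their choice; it is the $n$-th \emph{diagonal Pad\'e approximant} of $f$. The substitution $z=1/\zeta$ turns it into the usual approximant $[n/n]$ of $f(1/\zeta)$ at the origin.

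We write $\capa$ for the logarithmic capacity. The sequence $\pi_n$ converges to $f$ \emph{in capacity} in a domain $G$ if
$$
\capa\{z\in K:\ |f(z)-\pi_n(z)|\ge\varepsilon\}\to0
$$
for every $\varepsilon>0$ and every compact $K\subset G\cap\C$. With area in place of capacity we get convergence \emph{in measure}, which is weaker, since $\area X\le\pi(\capa X)^2$.

Our main result reads as follows.

\begin{thm}\label{mainthm0}
Let $G\subset\CC$ be a domain that contains $\infty$ and whose complement has positive capacity. Then there exist a function $f$ holomorphic in $G$, a compact set $K\subset G\cap\C$ and a constant $c>0$ such that
\begin{equation}\label{mainineq}
\area\{z\in K:\ |\pi_n(z)|\ge e^{n}\}\ge c\qquad\text{for all sufficiently large }n.
\end{equation}
In particular, no subsequence of $\{\pi_n\}$ converges to $f$ in $G$ in capacity, in measure, or almost everywhere.
\end{thm}

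The point of \eqref{mainineq} is that it holds for \emph{all} large $n$. The assumption on $G$ is sharp: by the theorem of Nuttall \cite{Nuttall} and Pommerenke \cite{Pommerenke}, if $\capa(\CC\setminus G)=0$, then $\pi_n\to f$ in capacity for every $f$ holomorphic in $G$.

\medskip

Let us recall the background; see \cite{ABMS,LubinskyRefl} for surveys. The obstacle to convergence is the presence of \emph{spurious} poles, that is, of poles of $\pi_n$ that correspond to no singularity of $f$. Wallin \cite{Wallin} found an entire function whose approximants are unbounded at every point other than the center of the expansion. Rakhmanov \cite{Rakhmanov} and Lubinsky \cite{LubinskyDiv} showed that, when the singularities of $f$ have positive capacity, the full sequence need not converge even in capacity. In such constructions the bad behavior is arranged along a sparse set of indices. So they were compatible with the conjecture made in 1961 by Baker, Gammel and Wills \cite{BGW}: if $f$ is meromorphic in the unit disk and holomorphic at the origin, then \emph{some subsequence} of $[n/n]$ converges to $f$ locally uniformly in the disk, away from the poles of $f$.

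That conjecture was disproved by Lubinsky \cite{LubinskyRR}, with a Rogers--Ramanujan continued fraction, and then by Buslaev \cite{Buslaev}, with an algebraic function. In both examples the approximants still converge in capacity in the disk. This agrees with the following weaker statement, proposed by Stahl \cite{StahlConj}.

\medskip
\noindent\textbf{Stahl's conjecture.} \emph{If $f$ is meromorphic in the unit disk and holomorphic at the origin, then some subsequence of its diagonal Pad\'e approximants converges to $f$ in capacity in the disk.}
\medskip

It is supported by Stahl's theory for functions with branch points \cite{StahlBranch} and, as far as we know, it has remained open. Theorem~\ref{mainthm0} with $G=\{|z|>1\}\cup\{\infty\}$ disproves it. In this case the construction is explicit (Section~\ref{sec:examples}), and it also gives an elementary counterexample to the original conjecture of Baker, Gammel and Wills.

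\medskip

A related work is the paper of Mart\'{\i}nez-Finkelshtein and Rakhmanov \cite{MR} on the zeros of iterated derivatives, where Pad\'e approximants are not considered. They follow polynomials with uncontrolled complex zeros through the quotient of two consecutive members of the sequence, and find that the evolution is driven by a germ at infinity. As they observe on the example of $z^n$ and $z^n-1$, this germ does not tell where the singularities are.

We carry the use of such quotients over to the sequence $\pi_n$, although the theorems of \cite{MR} themselves will not be needed. The quotient of two consecutive errors shows where a counterexample should be sought (Proposition~\ref{prop:ratio}). An ambiguity of the germ, similar to the one in \cite{MR}, appears in our construction. We build $f$ in such a way that, for every $n$, its first $2n+1$ coefficients are those of another function, which has poles of high order inside $G$ and is much easier to approximate. Then $\pi_n$ follows the wrong function.

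Several ingredients are classical. Lacunary series whose blocks imitate a pole go back to the examples of Perron, Gammel and Wallin. Moving a pole by re-expansion at a nearby point is Runge's device, and our error estimate is of the kind used in \cite{Nuttall,Pommerenke}. What we add is a cyclic arrangement of the blocks at three small sites, which leaves no index $n$ uncovered.

\section{Main results}\label{sec:main}

We denote by $\|h\|_X$ the supremum of $|h|$ on a set $X$. Zeros and poles are counted with multiplicity.

We begin with an observation that guides the construction.

\begin{prop}\label{prop:ratio}
Let $f$ be holomorphic in a domain $G\ni\infty$, and let $\pi$, $\pi^*$ be consecutive distinct members of the sequence $\{\pi_n\}$. Every pole of $\pi^*$ in $G$ belongs to a connected subset of $G$, not relatively compact in $G$, on which $|f-\pi^*|\ge|f-\pi|/3$.
\end{prop}

In other words, a spurious pole halts the improvement of the approximation along a path leading to the boundary. To keep spurious poles at all times while the approximation improves elsewhere, it is natural to make these paths very short and to let them change place.

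To this end, fix three pairwise disjoint closed disks $B_0,B_1,B_2\subset\C$, the \emph{sites}, such that the diameter of each does not exceed its distance to the other two. The indices of the sites, and of the objects $S_i$, $\sigma_i$, $E_i$, $K_i$, $L_i$ attached to them below, are read modulo $3$. We also fix the numbers
\begin{equation}\label{numbers}
k_j=1000^{\,j},\qquad m_j=10^{-8}k_j\quad(j\ge3),\qquad \kappa=\exp(-10^9),
\end{equation}
so that $\kappa^{m_j}=e^{-10k_j}$. No attempt has been made to optimize them.

Let $\rho>0$. Given monic polynomials $S_0,S_1,S_2$ of the same degree $p\ge1$, put
$$
\sigma_i(z)=\frac{|S_i(z)|^{1/p}}{\rho},\qquad K_i=\{\sigma_i\le\kappa\},\qquad L_i=\{\sigma_i<100\}.
$$
We say that these polynomials, together with compact sets $E_0,E_1,E_2$ and rational functions $T_j$, $\Phi_j$ ($j\ge j_0\ge3$) vanishing at infinity, form a \emph{$\rho$-system} if:
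\begin{enumerate}[(A)]
\item $L_i\subset B_i$ and $E_i\subset L_i\setminus K_i$;
\item $T_j$ has at most $k_j$ poles, all in $E_j$; $\Phi_j$ has exactly $m_j$ poles, all at zeros of $S_j$; and
$$
\Phi_j(z)-T_j(z)=\mathcal O\left(z^{-k_j-1}\right),\qquad z\to\infty;
$$
\item for every compact $X\subset\CC\setminus E_i$ we have $\|T_j\|_X\le e^{-k_j}$ for all sufficiently large $j\equiv i\pmod 3$;
\item $|\Phi_j|\ge e^{k_j}$ on $K_j$, and $|\Phi_j|\le1$ outside $L_j$.
\end{enumerate}
Thus, $T_j$ and $\Phi_j$ have almost the same germ at infinity, although on $K_j$ the first one is tiny and the second one is huge.

\begin{thm}\label{mainthm1}
There exists $\rho_0>0$, depending only on the sites, with the following property. Take any $\rho$-system with $\rho<\rho_0$ and any rational function $R$ without poles in $B_0\cup B_1\cup B_2\cup\{\infty\}$, and let $\pi_n$ be the diagonal Pad\'e approximants of
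\begin{equation}\label{deff}
f=R+\sum_{j\ge j_0}T_j .
\end{equation}
Then, with $K=K_0\cup K_1\cup K_2$,
\begin{enumerate}[(i)]
\item the inequality \eqref{mainineq} holds for some $c>0$;
\item if $p=1$, then for all large $n$ the function $\pi_n$ has at least $2\cdot10^{-8}n$ poles in $K$.
\end{enumerate}
\end{thm}

By (C), the series in \eqref{deff} converges locally uniformly in $\CC\setminus(E_0\cup E_1\cup E_2)$. In particular, $f$ is holomorphic on $K$. It remains to fit a $\rho$-system to a given domain.

\begin{thm}\label{mainthm2}
Let $G\ni\infty$ be a domain whose complement has positive capacity. Then the sites can be chosen so that for every sufficiently small $\rho>0$ there is a $\rho$-system with $E_i\subset\partial G$ and $K_i\subset G$, $i=0,1,2$.
\end{thm}

Theorem~\ref{mainthm0} follows at once from Theorem~\ref{mainthm2} and Theorem~\ref{mainthm1} with $R=0$. We also obtain a complete description of the domains in which convergent subsequences are guaranteed.

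\begin{cor}\label{cor}
For a domain $G\ni\infty$ the following conditions are equivalent:
\begin{enumerate}[(i)]
\item $\capa(\CC\setminus G)=0$;
\item for every $f$ holomorphic in $G$, the sequence $\pi_n$ converges to $f$ in capacity in $G$;
\item for every $f$ holomorphic in $G$, some subsequence of $\pi_n$ converges to $f$ in measure in $G$.
\end{enumerate}
\end{cor}

\begin{remark}
\begin{enumerate}[(a)]
\item The reason for having three sites is the following. For each $n$ there is one site at which we know nothing about $\pi_n$. Each of the other two carries one of the functions $\Phi_j$. The denominator $Q_n$ might spoil the approximation at one of them by gathering its zeros there, but it does not have enough zeros to do so at both.
\item Our set $K$ lies close to $\partial G$, and the part of $K$ where $\pi_n$ is large depends on $n$. Hence, we do not settle the local variant of Stahl's conjecture, which asks only for convergence in some neighborhood of the center of the expansion (see \cite{LubinskyRefl}). Nor do we settle the Baker--Gammel--Wills conjecture for entire functions, or Baker's patchwork conjecture \cite{Baker}.
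\end{enumerate}
\end{remark}

\section{Proof of Proposition~\ref{prop:ratio} and Theorem~\ref{mainthm1}}\label{sec:proof1}

\begin{proof}[Proof of Proposition~\ref{prop:ratio}]
Write $\pi=P/Q$ and $\pi^*=P^*/Q^*$ in lowest terms. These are consecutive convergents of the continued fraction of $f$, see \cite[Ch.~2]{NS}. Hence, $\deg Q<\deg Q^*$, $Q^*f-P^*=\mathcal O(z^{-\deg Q^*-1})$, and $a=P^*Q-PQ^*$ is a nonzero constant. The function $v=Q(Q^*f-P^*)/a$ is holomorphic in $G$ and vanishes at infinity, and
$$
1+v=\frac{Q^*(Qf-P)}{a},\qquad \frac{f-\pi^*}{f-\pi}=\frac{v}{1+v}.
$$
At a zero of $Q^*$ in $G$ we have $v=-1$. By the maximum principle, the component of $\{|v|>1/2\}$ that contains this zero is not relatively compact in $G$. On it, $|v/(1+v)|>1/3$.
\end{proof}

We turn to Theorem~\ref{mainthm1}, and fix a $\rho$-system with $\rho\le1$ and a function $R$. In this section $C$ stands for constants that depend \emph{only on the sites}. The constants implied by $\mathcal O(1)$, and the meaning of ``large $n$'', may depend on the system and on $R$. We put
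$$
K_i^-=\{\sigma_i\le\kappa/2\}.
$$
The theorem is a consequence of the following estimate.

\begin{prop}\label{prop:key}
There exists $\rho_0>0$, depending only on the sites, such that the following holds if $\rho<\rho_0$. For every large $n$ there are an index $l$ with $k_l\ge2n$ and a polynomial $H\not\equiv0$ of degree at most $1.1\,n$ such that
$$
\pi_n(z)-\Phi_l(z)=\mathcal O(1),
$$
uniformly in $n$ and in the points $z$ that satisfy
\begin{equation}\label{goodz}
z\in K_l,\qquad |H(z)|\ge e^{-6n}\,\|H\|_{K_l^-}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: change of the function.} Define $j=j(n)$ by
$$
k_j<2n\le k_{j+1},
$$
and replace the terms $T_{j+1}$, $T_{j+2}$ in \eqref{deff} by $\Phi_{j+1}$, $\Phi_{j+2}$. We get the function $\widetilde f=\Psi+h$, where
$$
\Psi=R+\sum_{j_0\le s<j}T_s+\Phi_{j+1}+\Phi_{j+2},\qquad h=T_j+\sum_{s\ge j+3}T_s .
$$
By (B), $\widetilde f-f=\mathcal O(z^{-2n-1})$ at infinity. Therefore, the polynomials from \eqref{pade} also satisfy
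\begin{equation}\label{padetilde}
Q_n\widetilde f-P_n=\mathcal O\left(z^{-n-1}\right),\qquad z\to\infty.
\end{equation}
Let $D$ be the monic denominator of the rational function $\Psi$. By (B) and \eqref{numbers}, for large $n$,
\begin{equation}\label{degD}
\deg D\le\deg R+\frac{k_j}{999}+10^{-8}\left(10^3+10^6\right)k_j\le\deg R+0.024\,n\le\frac n{10}.
\end{equation}
We take $H=DQ_n$.

\emph{Step 2: choice of the site.} Write $\{j+1,j+2\}=\{l,l'\}$ in such a way that
$$
N:=\|H\|_{K_l^-}\ge\|H\|_{K_{l'}^-}.
$$
Then $k_l\ge 2n$, and the indices $j,l,l'$ represent the three sites. Proposition~\ref{Aux1} from the Appendix gives
\begin{equation}\label{boundsH}
\|H\|_{L_j}\le\left(\frac C\rho\right)^{0.55\,n}N,\qquad \|H\|_{L_l\cup L_{l'}}\le\left(\frac{200}{\kappa}\right)^{1.1\,n}N .
\end{equation}

To damp the contributions of the sites $j$ and $l'$ we use the polynomial
$$
W=S_j^{\,a}\,S_{l'}^{\,b},\qquad a=\lfloor 0.7\,n/p\rfloor,\quad b=\lfloor 0.2\,n/p\rfloor .
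$$
Let $\delta$ be the least distance between two sites, and let $\Delta$ be the diameter of their union. All zeros of $W$ lie in $B_j\cup B_{l'}$, hence at a distance at least $\delta$ from any $z\in B_l$. For such a $z$ and for $\zeta\in L_j$ we get
$$
|W(\zeta)/W(z)|\le(100\rho/\delta)^{pa}(\Delta/\delta)^{pb}.
$$
For $\zeta\in L_{l'}$ the same bound holds with $a$ and $b$ interchanged. Finally, if $\zeta\in B_l$ and $x$ is a zero of $W$, then $|\zeta-x|\le2|z-x|$ by our assumption on the sites. Thus, for $z\in B_l$,
\begin{equation}\label{boundsW}
\frac{\|W\|_{L_j}}{|W(z)|}\le\mathcal O(1)\,(C\rho)^{0.7\,n},\qquad
\frac{\|W\|_{L_{l'}}}{|W(z)|}\le\mathcal O(1)\,(C\rho)^{0.2\,n},\qquad
\frac{\|W\|_{L_l}}{|W(z)|}\le2^n .
\end{equation}

\emph{Step 3: a formula for the error.} By (A), $L_s\setminus K_s$ is an open neighborhood of $E_s$ for $s=0,1,2$. Fix, independently of $n$, a cycle $\Gamma_s$ in $L_s\setminus(K_s\cup E_s)$ whose winding number is $1$ on $E_s$ and $0$ outside $L_s\setminus K_s$. Split $h=h_0+h_1+h_2$, where $h_s$ collects the terms whose index is congruent to $s$ modulo $3$; this function is holomorphic in $\CC\setminus E_s$. The indices of $h_s$ and $\Gamma_s$ are also read modulo $3$. The first term of $h_l$ is $T_{l+3}$, and $k_{l+3}=10^9k_l\ge2\cdot10^9n$. So, by (C), for large $n$,
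\begin{equation}\label{boundsh}
\|h_j\|_{\Gamma_j}\le1,\qquad\|h_{l'}\|_{\Gamma_{l'}}\le1,\qquad\|h_l\|_{\Gamma_l}\le2\exp\left(-2\cdot10^9\,n\right).
\end{equation}

Consider the function
$$
Y=DW\bigl(Q_n\widetilde f-P_n\bigr)=HW\bigl(\widetilde f-\pi_n\bigr).
$$
Since $D\Psi$ is a polynomial, $Y$ is the sum of $HWh$ and a polynomial, so it is holomorphic in $\C\setminus(E_0\cup E_1\cup E_2)$. By \eqref{degD}, $\deg(DW)\le n$, and \eqref{padetilde} shows that $Y$ vanishes at infinity.

Let $z\in K_l$. All three cycles have winding number $0$ at $z$, and Cauchy's formula expresses $2\pi i\,Y(z)$ as the integral of $Y(\zeta)/(z-\zeta)$ over $\Gamma_0+\Gamma_1+\Gamma_2$. By Cauchy's theorem, neither the polynomial part of $Y$ nor the terms $HWh_{s'}$ with $s'\ne s$ contribute to the integral over $\Gamma_s$. Hence, if $H(z)\neq0$,
\begin{equation}\label{remainder}
\widetilde f(z)-\pi_n(z)=\sum_{s=0}^2\frac1{2\pi i}\int_{\Gamma_s}\frac{H(\zeta)}{H(z)}\,\frac{W(\zeta)}{W(z)}\,\frac{h_s(\zeta)}{z-\zeta}\,d\zeta .
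\end{equation}

\emph{Step 4: the estimate.} Let $z$ satisfy \eqref{goodz}. The cycles are fixed and disjoint from the compact set $K$. Inserting \eqref{boundsH}, \eqref{boundsW} and \eqref{boundsh} in \eqref{remainder} we obtain
$$
\bigl|\widetilde f(z)-\pi_n(z)\bigr|\le\mathcal O(1)\left(\theta_1^n+\theta_2^n+\theta_3^n\right),
$$
where the three terms come from the sites $j$, $l'$ and $l$, respectively:
\begin{gather*}
\theta_1=e^6\left(\frac C\rho\right)^{0.55}(C\rho)^{0.7},\qquad
\theta_2=e^6\left(\frac{200}\kappa\right)^{1.1}(C\rho)^{0.2},\\
\theta_3=2e^6\left(\frac{200}\kappa\right)^{1.1}\exp\left(-2\cdot10^9\right).
\end{gather*}
Since $\kappa^{-1.1}=\exp(1.1\cdot10^9)$, we have $\theta_3<1$. The numbers $\theta_1$ and $\theta_2$ are multiples of $\rho^{0.15}$ and $\rho^{0.2}$, with factors that depend only on the sites. We choose $\rho_0\le1$ so that both are less than $1$ for $\rho<\rho_0$. Then $\widetilde f(z)-\pi_n(z)=\mathcal O(1)$.

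It remains to notice that on $K_l$,
$$
\bigl|\widetilde f-\Phi_l\bigr|\le\|R\|_K+\sum_{s\ge j_0}\|T_s\|_K+\|\Phi_{l'}\|_{K_l}=\mathcal O(1)
$$
by (B), (C) and (D).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm1}]
Let $\rho<\rho_0$, let $n$ be large, and take $l$ and $H$ from Proposition~\ref{prop:key}. By (D), $|\Phi_l|\ge e^{2n}$ on $K_l$. Therefore, at all points satisfying \eqref{goodz},
\begin{equation}\label{conclusion}
|\pi_n(z)|\ge e^n\qquad\text{and}\qquad|\pi_n(z)-\Phi_l(z)|<|\Phi_l(z)|.
\end{equation}

Fix $r>0$, independent of $n$, such that for $i=0,1,2$ every closed disk of radius $r$ centered in $K_i^-$ lies in $K_i$. Apply Proposition~\ref{Aux2} to the disk of radius $r$ centered at a point where $|H|$ attains its maximum on $K_l^-$. Since $5\deg H\le6n$, condition \eqref{goodz} holds on a family of concentric circles whose radii fill a set of length at least $r/2$. The union of these circles has area at least $\pi r^2/4$, which proves \textit{(i)}.

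If $p=1$, then $K_l$ is a disk centered at the zero of $S_l$. By Proposition~\ref{Aux2}, applied to this disk, \eqref{goodz} and hence \eqref{conclusion} hold on some concentric circle. Inside this circle $\Phi_l$ has $m_l$ poles and, by (D), no zeros. By Rouch\'e's theorem for meromorphic functions, $\pi_n$ has at least $m_l=10^{-8}k_l\ge2\cdot10^{-8}n$ poles there. This proves \textit{(ii)}.
\end{proof}

\section{Proof of Theorem~\ref{mainthm2} and Corollary~\ref{cor}}\label{sec:proof2}

This section is not needed for the case of the disk. For a compact set $X\subset\C$ of positive capacity, let $\mu_X$ be its equilibrium measure, and let
$$
V_X(z)=\int\log|z-t|\,d\mu_X(t),\qquad g_X=V_X-\log\capa X .
$$
The Green function $g_X$ is subharmonic and nonnegative in $\C$, vanishes in the interior of $X$, and decreases when $X$ grows. The set $X$ is \emph{regular} if $g_X=0$ on $X$. We will use the following facts; for the first three see \cite[Chs.~3 and~5]{Ransford} and \cite[Ch.~III]{SaTo}.

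\begin{enumerate}[(F1)]
\item The Fekete polynomials $F_k$ of $X$ are monic, of degree $k$, and have all their zeros in $X$. As $k\to\infty$, $\|F_k\|_X^{1/k}\to\capa X$, and $\frac1k\log|F_k|-V_X\to0$ uniformly on compact subsets of $\CC\setminus X$.
\item (Bernstein--Walsh) A polynomial $F$ of degree $k$ satisfies $|F|\le\|F\|_X\,e^{kg_X}$ in $\C$.
\item A plane domain $G$ is non-thin at each of its boundary points $\zeta$: if $u$ is subharmonic near $\zeta$, then $u(\zeta)=\limsup_{G\ni z\to\zeta}u(z)$.
\item (Ancona \cite{Ancona}) $X$ contains regular compact subsets whose capacity is arbitrarily close to $\capa X$.
\end{enumerate}

First we construct the polynomials $S_i$.

\begin{prop}\label{prop:lemniscate}
Let $G\ni\infty$ be a domain, and let $E\subset\partial G$ be a regular compact set with $\rho\le\capa E\le2\rho$. For every sufficiently large $p$ there is a monic polynomial $S$ of degree $p$ such that $\sigma=|S|^{1/p}/\rho$ satisfies
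$$
E\subset\{\sigma<100\},\qquad\{\sigma\le1/4\}\subset\Omega:=G\cap\{g_E<1\}.
$$
\end{prop}

\begin{proof}
The set $\Omega$ is open and bounded. Exhaust it by compact sets $X_1\subset X_2\subset\dots$ of positive capacity whose interiors cover $\Omega$. The functions $g_{X_s}$ decrease to a subharmonic function $u\ge0$ that vanishes in $\Omega$. Since $E$ is regular, $G$ coincides with $\Omega$ near every point of $E$, so that $u=0$ on $E$ by (F3). Hence, the increasing open sets $\{g_{X_s}<1\}$ cover $E$, and one of them contains $E$. For the corresponding $X=X_s$,
$$
0\le g_X<1\ \text{ on }E,\qquad 0\le g_E<1\ \text{ on }X.
$$
By Fubini's theorem, $\int V_X\,d\mu_E=\int V_E\,d\mu_X$. It follows that $|\log\capa X-\log\capa E|\le1$, and so
$$
\rho/e\le\capa X\le2e\rho .
$$

Let $S$ be the Fekete polynomial of $X$ of a large degree $p$. By (F1) and (F2), on $E$ we have
$$
|S|^{1/p}\le2e\capa X\le4e^2\rho<100\rho .
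$$
On the other hand, $\CC\setminus\Omega$ is a compact subset of $\CC\setminus X$, and $V_X\ge\log(\rho/e)>\log(\rho/4)$ everywhere. By (F1), $\sigma>1/4$ outside $\Omega$ when $p$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm2}]
The equilibrium measure of $\CC\setminus G$ is supported on $\partial G$ and does not charge sets of zero capacity. In particular, its support is infinite. As sites we take sufficiently small disks $B_i$ centered at three different points of this support. If $B_i'$ is the concentric closed disk of half the radius, then $\partial G\cap B_i'$ has positive capacity.

Let $\gamma$ be a continuous map of $[0,1]$ onto $B_i'$. The function
$$
t\mapsto\capa\bigl(\partial G\cap\gamma([0,t])\bigr)
$$
vanishes at $t=0$. It is continuous, because capacity is continuous along decreasing sequences of compact sets and along increasing sequences of Borel sets, and is not affected by a single point. So for all small $\rho$ the set $\partial G\cap B_i'$ has a compact subset of capacity $2\rho$. By (F4), it has a regular compact subset $E_i$ with $\rho\le\capa E_i\le2\rho$.

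Take $S_i$ from Proposition~\ref{prop:lemniscate}, with a common degree $p$ that is a power of $10$. Then $K_i\subset G$ and $E_i\subset L_i\setminus K_i$. Every point of $L_i$ is within $100\rho$ of a zero $x$ of $S_i$. As $g_{E_i}(x)<1$, we have $\dist(x,E_i)\le e^{V_{E_i}(x)}\le2e\rho$. Therefore, $L_i\subset B_i$ for small $\rho$, and (A) holds.

Now let $j\equiv i\pmod 3$ be so large that $p$ divides $m_j$. We drop the indices from $k_j$, $m_j$, $E_i$, $S_i$, $\sigma_i$. With the Fekete polynomial $F_k$ of $E$, set
$$
w_j=\frac{e^{4k}\,(\capa E)^k\,(\kappa\rho)^m}{F_k\,S^{m/p}},\qquad\text{so that}\qquad
|w_j|=e^{4k}\,\frac{(\capa E)^k}{|F_k|}\left(\frac\kappa\sigma\right)^m .
$$
The zeros of $F_k$ lie in $\partial G$, and those of $S$ lie in $G$. Let $\Phi_j$ be the sum of the principal parts of $w_j$ at the zeros of $S$, and let
$$
T_j=\Phi_j-w_j .
$$
Since $w_j=\mathcal O(z^{-k-m})$ at infinity, (B) holds.

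Let $X\subset\CC\setminus E$ be compact. The set
$$
X'=\bigl(X\cap\{\sigma\ge1/4\}\bigr)\cup\{\sigma=1/4\}\cup\{\sigma=1/8\}
$$
is also a compact subset of $\CC\setminus E$. Since $V_E\ge\log\capa E$, (F1) gives $|F_k|\ge(e^{-1}\capa E)^k$ on $X'$ for large $j$, whence
$$
\|w_j\|_{X'}\le e^{5k}(8\kappa)^m=e^{-5k}8^m\le e^{-4k}.
$$
The polynomial $F_k$ has no zeros in $\{\sigma\le1/4\}$. Thus, uniformly for $\sigma(z)\ge1/4$,
$$
\Phi_j(z)=\frac1{2\pi i}\int_{\sigma=1/8}\frac{w_j(\zeta)}{z-\zeta}\,d\zeta=\mathcal O\left(e^{-4k}\right),\qquad j\to\infty .
$$
This gives the second inequality in (D) for large $j$. It also shows that $T_j=\mathcal O(e^{-4k})$ on $X\cap\{\sigma\ge1/4\}$ and on $\{\sigma=1/4\}$. By the maximum principle the same bound holds on $\{\sigma\le1/4\}$, and (C) follows.

Finally, $K_i$ is a compact subset of $\{g_E<1\}\setminus E$. By (F1), $|F_k|\le(e\capa E)^k$ on $K_i$ for large $j$, so that there
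$$
|\Phi_j|\ge|w_j|-|T_j|\ge e^{3k}-1\ge e^k .
$$
Hence, (D) holds if $j_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The implication \textit{(i)}$\Rightarrow$\textit{(ii)} is the Nuttall--Pommerenke theorem. Convergence in capacity implies convergence in measure, so \textit{(ii)}$\Rightarrow$\textit{(iii)}. If \textit{(i)} fails, then the function $f$ from Theorem~\ref{mainthm0} is bounded on $K$ and satisfies \eqref{mainineq}, so that \textit{(iii)} fails too.
\end{proof}

\section{Some examples}\label{sec:examples}

In the setting of Stahl's conjecture everything can be written down. Let $G=\{|z|>1\}\cup\{\infty\}$ and $\omega=e^{2\pi i/3}$, and let $B_j$ be the disk of radius $1/4$ centered at $\omega^j$. For $0<\rho<1/408$ put
$$
x_j=(1+2\rho)\,\omega^j,\qquad y_j=(1-2\rho)\,\omega^j,\qquad S_j(z)=z-x_j,\qquad E_j=\{|z-y_j|\le\rho\}.
$$
Then $K_j=\{|z-x_j|\le\kappa\rho\}\subset G$, $E_j\subset\{|z|\le1-\rho\}$, and (A) holds.

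The polynomial
$$
q_k(u)=\frac{1-u^k}{1-u}=1+u+\dots+u^{k-1}
$$
has the same first $k$ Taylor coefficients as $1/(1-u)$. We differentiate both functions a number of times proportional to $k$, which is the regime studied in \cite{MR}. This keeps a high order of contact and turns the simple pole into a pole of order proportional to $k$. Namely, with $k=k_j$, $m=m_j$ and
$$
u=\frac{x_j-y_j}{z-y_j},\qquad\text{so that}\qquad z-x_j=(z-y_j)(1-u),
$$
we define
\begin{equation}\label{explicit}
T_j(z)=e^{k}\left(\frac{\kappa\rho}{z-y_j}\right)^{m}\frac{q_k^{(m-1)}(u)}{(m-1)!},\qquad
\Phi_j(z)=e^{k}\left(\frac{\kappa\rho}{z-x_j}\right)^{m}.
\end{equation}
The only pole of $T_j$ is $y_j$, and its order is $k$. Since
$$
(1-u)^{-m}-\frac{q_k^{(m-1)}(u)}{(m-1)!}=\mathcal O\left(u^{k-m+1}\right),\qquad u\to0,
$$
we get (B). If $|z-y_j|\ge\rho$, then $|u|\le4$, and
$$
|T_j(z)|\le e^k\kappa^m\sum_{s=m-1}^{k-1}\binom s{m-1}4^{s-m+1}\le e^{-9k}\sum_{s=0}^{k-1}5^s\le e^{-k}.
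$$
This is (C), and (D) is immediate.

Consequently, for small $\rho$ Theorem~\ref{mainthm1} applies to $f=\sum_{j\ge3}T_j$, with $T_j$ given by \eqref{explicit}. In the variable $\zeta=1/z$ we have a function holomorphic in a neighborhood of the closed unit disk, and three closed disks contained in $|\zeta|<1$. For every large $n$, the approximant $[n/n]$ has at least $2\cdot10^{-8}n$ poles in these three disks, and its modulus is at least $e^n$ on a part of them of area at least $c$.

\medskip

Positivity does not help. Expand the function just constructed as $f(z)=\sum_{s\ge1}c_sz^{-s-1}$. Since $\sum|c_s|<\infty$, we can take $A>2\sum|c_s|$. Then
$$
d\mu(e^{i\theta})=\Bigl(1+\frac2A\operatorname{Re}\sum_{s\ge1}c_se^{-is\theta}\Bigr)\frac{d\theta}{2\pi}
$$
is a probability measure on the unit circle with a strictly positive real-analytic density. Its Cauchy transform is
$$
\int\frac{d\mu(t)}{z-t}=\frac1A\left(\frac Az+f(z)\right),\qquad|z|>1.
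$$
By Theorem~\ref{mainthm1} with $R(z)=A/z$, no subsequence of the diagonal Pad\'e approximants of this Cauchy transform converges to it in measure in $|z|>1$. For a positive measure on a real segment, by contrast, Markov's theorem gives locally uniform convergence of the whole sequence outside the segment.

\appendix

\section{Auxiliary results}\label{appendix}

Here we prove the two estimates for polynomials used in Section~\ref{sec:proof1}. Neither requires any information about the location of the zeros.

\begin{prop}\label{Aux1}
For a $\rho$-system with $\rho\le1$ and any polynomial $H$ of degree at most $d$,
\begin{enumerate}[(i)]
\item $\|H\|_{L_i}\le(200/\kappa)^d\,\|H\|_{K_i^-}$;
\item if $i$ and $i'$ are different sites, then
$$
\|H\|^2_{B_0\cup B_1\cup B_2}\le(C/\rho)^d\,\|H\|_{K_i^-}\,\|H\|_{K_{i'}^-},
$$
where $C\ge1$ depends only on the sites.
\end{enumerate}
\end{prop}

\begin{proof}
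We may assume that $H$ is monic and $\deg H=d$. Assertion \textit{(i)} follows from the maximum principle for $H^p/S_i^d$ in $\CC\setminus K_i^-$.

For \textit{(ii)}, let $\delta$ be the least distance between two sites and $\Delta$ the diameter of their union $B$. For $x\in\C$ put $M(x)=\max_{z\in B}|z-x|$; then $M(x)\le\dist(x,B_s)+\Delta$ for each site $s$. The lemniscate $K_s^-\subset B_s$ has capacity $\kappa\rho/2$. So the potential $V_s(x)=\int\log|z-x|\,d\mu_s(z)$ of its equilibrium measure $\mu_s$ satisfies
$$
V_s(x)\ge\log(\kappa\rho/2)\qquad\text{and}\qquad V_s(x)\ge\log\dist(x,B_s).
$$
It follows that
$$
\log M(x)-V_s(x)\le
\begin{cases}
\log(1+2\Delta/\delta), & \text{if }\dist(x,B_s)\ge\delta/2,\\[2pt]
\log\bigl((\delta+2\Delta)/(\kappa\rho)\bigr), & \text{otherwise.}
\end{cases}
$$
For a given $x$ the second case occurs for at most one site. Therefore,
$$
2\log M(x)\le V_i(x)+V_{i'}(x)+\log(C/\rho).
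$$
Summing over the zeros $x$ of $H$ we get
$$
2\log\|H\|_B\le\int\log|H|\,d\mu_i+\int\log|H|\,d\mu_{i'}+d\log(C/\rho),
$$
which implies \textit{(ii)}.
\end{proof}

The second estimate is a standard variant of Cartan's lemma.

\begin{prop}\label{Aux2}
Let $H\not\equiv0$ be a polynomial of degree at most $d$, $z_0\in\C$ and $r>0$. The set of $s\in(0,r)$ for which
$$
\min_{|z-z_0|=s}|H(z)|\ge e^{-5d}\max_{|z-z_0|\le r}|H(z)|
$$
has length at least $r/2$.
\end{prop}

\begin{proof}
We may assume that $z_0=0$, $r=1$ and $H$ is not constant. If $t_1,t_2,\dots$ are the moduli of the zeros of $H$, then
$$
\log\frac{\max_{|z|\le1}|H|}{\min_{|z|=s}|H|}\le\sum_\nu\psi(s,t_\nu),\qquad\psi(s,t)=\log\frac{1+t}{|s-t|}\ge0 .
$$
For $0\le t\le1$,
$$
\int_0^1\psi(s,t)\,ds=\log(1+t)+1-t\log t-(1-t)\log(1-t)\le1+2\log2<\frac52,
$$
and for $t\ge1$ the function $\psi(s,t)$ decreases in $t$. By Chebyshev's inequality, the sum exceeds $5d$ on a set of length at most $1/2$.
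\end{proof}

\begin{thebibliography}{99}

\bibitem{Ancona}
A.~Ancona.
\newblock D\'emonstration d'une conjecture sur la capacit\'e et l'effilement.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 297:393--395, 1983.

\bibitem{ABMS}
A.~I. Aptekarev, V.~I. Buslaev, A.~Mart\'{\i}nez-Finkelshtein, and S.~P. Suetin.
\newblock Pad\'e approximants, continued fractions, and orthogonal polynomials.
\newblock {\em Russian Math. Surveys}, 66(6):1049--1131, 2011.

\bibitem{Baker}
G.~A. Baker, Jr.
\newblock Counter-examples to the Baker--Gammel--Wills conjecture and patchwork convergence.
\newblock {\em J. Comput. Appl. Math.}, 179:1--14, 2005.

\bibitem{BGW}
G.~A. Baker, Jr., J.~L. Gammel, and J.~G. Wills.
\newblock An investigation of the applicability of the Pad\'e approximant method.
\newblock {\em J. Math. Anal. Appl.}, 2:405--418, 1961.

\bibitem{Buslaev}
V.~I. Buslaev.
\newblock On the Baker--Gammel--Wills conjecture in the theory of Pad\'e approximants.
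\newblock {\em Sb. Math.}, 193(6):811--823, 2002.

\bibitem{LubinskyDiv}
D.~S. Lubinsky.
\newblock Divergence of complex rational approximations.
\newblock {\em Pacific J. Math.}, 108:141--153, 1983.

\bibitem{LubinskyRR}
D.~S. Lubinsky.
\newblock Rogers--Ramanujan and the Baker--Gammel--Wills (Pad\'e) conjecture.
\newblock {\em Ann. of Math. (2)}, 157:847--889, 2003.

\bibitem{LubinskyRefl}
D.~S. Lubinsky.
\newblock Reflections on the Baker--Gammel--Wills (Pad\'e) conjecture.
\newblock In {\em Analytic Number Theory, Approximation Theory, and Special Functions}, pages 561--571. Springer, New York, 2014.

\bibitem{MR}
A.~Mart\'{\i}nez-Finkelshtein and E.~A. Rakhmanov.
\newblock Flow of the zeros of polynomials under iterated differentiation.
\newblock Preprint, arXiv, 2024.

\bibitem{NS}
E.~M. Nikishin and V.~N. Sorokin.
\newblock {\em Rational Approximations and Orthogonality}.
\newblock Amer. Math. Soc., Providence, RI, 1991.

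\bibitem{Nuttall}
J.~Nuttall.
\newblock The convergence of Pad\'e approximants of meromorphic functions.
\newblock {\em J. Math. Anal. Appl.}, 31:147--153, 1970.

\bibitem{Pommerenke}
Ch.~Pommerenke.
\newblock Pad\'e approximants and convergence in capacity.
\newblock {\em J. Math. Anal. Appl.}, 41:775--780, 1973.

\bibitem{Rakhmanov}
E.~A. Rakhmanov.
\newblock On the convergence of Pad\'e approximants in classes of holomorphic functions.
\newblock {\em Math. USSR-Sb.}, 40:149--155, 1981.

\bibitem{Ransford}
T.~Ransford.
\newblock {\em Potential Theory in the Complex Plane}.
\newblock Cambridge University Press, Cambridge, 1995.

\bibitem{SaTo}
E.~B. Saff and V.~Totik.
\newblock {\em Logarithmic Potentials with External Fields}.
\newblock Springer, Berlin, 1997.

\bibitem{StahlConj}
H.~Stahl.
\newblock Conjectures around the Baker--Gammel--Wills conjecture.
\newblock {\em Constr. Approx.}, 13:287--292, 1997.

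\bibitem{StahlBranch}
H.~Stahl.
\newblock The convergence of Pad\'e approximants to functions with branch points.
\newblock {\em J. Approx. Theory}, 91:139--204, 1997.

\bibitem{Wallin}
H.~Wallin.
\newblock The convergence of Pad\'e approximants and the size of the power series coefficients.
\newblock {\em Applicable Anal.}, 4:235--251, 1974.

\end{thebibliography}

\end{document}
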